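\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{lemma}{LEMMA}[section]
\newtheorem{theorem}[lemma]{THEOREM}
\newtheorem{prop}[lemma]{PROPOSITION}
\newtheorem{cor}[lemma]{COROLLARY}
\newtheorem{definition}[lemma]{DEFINITION}
\newtheorem{question}[lemma]{QUESTION}
\def\CC{{\bf C}}
\def\QQ{{\bf Q}}
\def\RR{{\bf R}}
\def\PP{{\bf P}}
\def\OO{{\mathcal O}}
\def\JJ{{\mathcal J}}
\def\la{\langle}
\def\ra{\rangle}

\title[Bogomolov's lemma along integral curves]
{Bogomolov's lemma along integral curves\\ and hyperbolicity relative to a nef class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a projective manifold of dimension $n$, $P$ a nef class and $E$ a sheaf of logarithmic one-forms with $c_1(E)\cdot P^{n-1}>0$. We show that, outside a proper subvariety, $P$ has a metric of strictly positive curvature along every holomorphic curve annihilated by $E$. We assume neither that $E$ is integrable nor anything about its singularities, and $P$ need not come from a fibration. As consequences, the Mordell--Vojta height inequality for entire curves extends from fibrations by curves to all nef classes of numerical dimension $n-1$, and McQuillan's theorem extends to a class of foliations in every dimension. We also prove the Green--Griffiths--Lang conjecture for nondegenerate maps from $\CC^{n-1}$ when $X$ is of general type with nef cotangent bundle.
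\end{abstract}

\maketitle

\section{Introduction and acknowledgements}

This paper has two aims: (1) to prove a form of the Castelnuovo--De Franchis--Bogomolov lemma that controls the transcendental integral curves of a Pfaffian system (Theorem~\ref{main}), and (2) to deduce hyperbolicity statements in every dimension (Section~5).

Lu \cite{Lu} and Campana \cite{Ca} expect the special manifolds to be exactly those with vanishing Kobayashi pseudometric. The core fibration reduces one half of this to the hyperbolicity of pairs of general type. For surfaces, the Green--Griffiths--Lang conjecture and the sharp second main theorem were recently proved by Guo, Hou and Xie \cite{GHX1,GHX2}, following McQuillan \cite{Mc} and Brunella \cite{Br}. The corresponding statements for algebraic curves have been announced in all dimensions by OpenAI \cite{OA}. For entire curves the conjecture is open from dimension three on, and \emph{we do not prove it here}.

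Its difficulty is that jet differentials stop at a system of differential equations whose tautological class is not big. In \cite{Mc,Br,GHX1} one goes further by analyzing the singularities of that system. We give a global argument instead, which applies when the class is nef and misses bigness by one dimension. For equations of hypersurfaces we show that a nef class cannot miss it by more. If the class comes from a fibration by curves, one is in the situation of Grauert \cite{Gr}, Vojta \cite{Vo} and Yamanoi \cite{Ya}. We replace the missing fibration by a family of curves of very small height. For earlier results on maps from $\CC^{n-1}$ tangent to a foliation, see \cite{GPR}.

Several ideas are borrowed. Bogomolov's lemma was applied to invariant algebraic hypersurfaces by Brunella and Mendes \cite{BM}. The $\partial\bar\partial$ computation in Section~4 is akin to Demailly's in \cite{De}, and the norm used there is that of Narasimhan and Simha. Lemma~\ref{lines} is modelled on Zhang's theorem on successive minima \cite{Zh}. The cutting procedure of Section~3 combines Siegel's lemma with multiplier ideals, in the spirit of Angehrn and Siu \cite{AS}.

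\section{Preliminaries on bases and heights}

Throughout, $X$ is a complex projective manifold of dimension $n\ge 2$, $D$ is a reduced simple normal crossing divisor, possibly zero, and $P$ is a nef $\RR$-divisor. We fix a very ample $A$ with $A-K_X$ very ample. We use three known results.

\smallskip\noindent
(P1) If $M$ and $G$ are nef on a variety of dimension $N$ and $M^N>NM^{N-1}G$, then $M-G$ is big (Siu; \cite[2.2.15]{La}).

\noindent
(P2) The logarithmic cotangent bundle of a smooth projective surface with simple normal crossing boundary has no big invertible subsheaf (Bogomolov, Sommese; \cite[6.9]{EV}).

\noindent
(P3) Let $\pi:W\to B$ be a surjective morphism of projective manifolds, $\Theta$ an effective $\QQ$-divisor and $\Lambda$ a divisor with $\Lambda-\Theta$ semiample. Then $\pi_*(\OO(K_{W/B}+\Lambda)\otimes\JJ(\Theta))$ has a semipositive singular metric. Hence its torsion free quotients have pseudoeffective determinant (Berndtsson, P\u aun, Takayama; see \cite{HPS}).

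\smallskip
In this section and the next we assume
$$P^n=0,\qquad A\cdot P^{n-1}=1.$$

\begin{definition}
A \emph{base} is a generically finite surjection $b:B\to X$ from a projective manifold. Put $A_B=b^*A$, $P_B=b^*P$ and
$$\deg F=F\cdot P_B^{n-1}/\deg b$$
for a divisor $F$ on $B$. If $\pi:W\to B$ is a surjection of relative dimension $r$ from a projective variety, put
$$\la M_0\cdots M_r\ra=M_0\cdots M_r\cdot\pi^*P_B^{n-1}/\deg b,$$
and let $(M_1\cdots M_r)$ be the intersection number on a general fiber.
\end{definition}

We omit $\pi^*$ from the notation. Thus $\la FM_1\cdots M_r\ra=\deg F\cdot(M_1\cdots M_r)$, $\deg A_B=1$ and $\deg P_B=0$. A divisor on $B$ is \emph{negligible} if its image in $X$ has codimension at least two; it then has degree zero. Degrees and slopes of torsion free sheaves are defined by their determinants. They are unchanged by pulling back, modulo torsion, to a base $B'$ over $B$. We call this operation a base change.

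\begin{lemma}\label{big}
Suppose that $M+G$ is nef on $W$ for some nef $G$ on $B$, and that $\la M^{r+1}\ra>0$. Then $M+tP_B$ is big for $t\gg0$. In particular, if $F$ is a divisor on $B$ of positive degree, then $F+tP_B$ is big for $t\gg0$.
\end{lemma}

{\bf Proof}: Put $N=n+r$ and $M_t=M+G+tP_B$. Since $P_B^n=0$ and $G^2P_B^{n-1}=0$,
$$M_t^N-NM_t^{N-1}G=\binom{N}{n-1}t^{n-1}M^{r+1}P_B^{n-1}+O(t^{n-2}).$$
Now apply (P1). \qed

\begin{lemma}\label{lines}
Let $V\neq0$ be a torsion free sheaf on $B$ and let $\varepsilon>0$.

{\rm (a)} If $V$ has slope $\mu$, then after a base change it has an invertible subsheaf of degree $>\mu-\varepsilon$.

{\rm (b)} If all nonzero torsion free quotients of $V$ have slope $\ge\mu$, then after a base change $V$ is generically spanned by such subsheaves.
\end{lemma}

{\bf Proof}: (a) After blowing up $B$, we may assume that $V$ is locally free. Let $\xi$ be the dual of the tautological line on the bundle $\PP(V)$ of lines in $V$. For a subvariety $W\subset\PP(V)$ dominating $B$, of relative dimension $r$, put
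$$d=(\xi^r),\qquad h(W)=\frac{\la\xi^{r+1}\ra}{(r+1)d}.$$
Then $h(\PP(V))=-\mu$. Let $r\ge1$ and $\eta>0$. By Lemma~\ref{big}, the class $\xi-(h(W)-\eta)A_B+tP_B$ is represented on $W$ by an effective $\RR$-divisor $Z$. On $Z$ we have
$$(\xi^{r-1})=d,\qquad \la\xi^r\ra=d\,(rh(W)+\eta).$$
The components not dominating $B$ contribute nonnegatively to the second number, as $\xi$ is relatively ample. So some dominating component has $h\le h(W)+\eta$. We repeat this with $\eta$ small until $r=0$. A resolution of the last subvariety is a base on which the tautological line has degree $>\mu-\varepsilon$.

(b) The hypothesis survives base change, by Galois descent of the Harder--Narasimhan filtration \cite{GKP}. We use induction on the rank. By (a), $V$ has a saturated subsheaf $N_1$ of rank one and degree $>\mu-\varepsilon$. By induction, $V/N_1$ is generically spanned by invertible subsheaves $N_2$ of degree $>\mu-\varepsilon$. It suffices to find, in the preimage $V_2$ of each $N_2$, an invertible subsheaf of degree $>\mu-\varepsilon$ not contained in $N_1$.

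By extracting roots of a section of $A$, we see that the degrees of effective divisors on bases over $B$ are dense in $[0,\infty)$. So we may choose $G\ge0$ with
$$\mu-\varepsilon<\deg N_1(-G)<\deg N_2 .$$
Split $V_2$ at the generic points of $G$, and replace it there by $N_1(-G)\oplus N_2$. The resulting subsheaf has slope $>\deg N_1(-G)$. By (a) it has an invertible subsheaf of degree $>\deg N_1(-G)$, and this cannot lie in $N_1$. \qed

\section{A family of curves of small height}

If $P$ were the pullback of an ample class under a fibration by curves, the fiber through a variable point would give a family as below with $\delta=0$. Given $e:W\to X$, we write $A,H,\dots$ for $e^*A,e^*H,\dots$

\begin{theorem}\label{curves}
There is a constant $C_0$ with the following property. For every $\delta>0$ there are a base $b:B\to X$, a projective manifold $W$, a surjection $\pi:W\to B$ whose general fibers are connected curves, a morphism $e:W\to X$ nonconstant on these curves, and a section $x$ of $\pi$, defined outside codimension two, such that $e\circ x=b$ and
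$$\la A^2\ra\le\delta,\qquad \la S^2\ra\ge-C_0 .$$
Here $S$ is the closure of the image of $x$.
\end{theorem}

Let $\lambda$ be large. Below, $C$ denotes various constants independent of $\lambda$. Choose an integral divisor $P_\lambda$ such that $P_\lambda-\lambda P$ is ample and stays bounded in $N^1(X)_\RR$, and put
$$H=K_X+(n+3)A+P_\lambda .$$
Then $H$ and $H-K_X$ are very ample, $H-A-\lambda P$ is nef, and $H\cdot P^{n-1}\le C$.

\begin{definition}
A \emph{good $r$-family} is a normal variety $W$ with a finite morphism $(\pi,e):W\to B\times X$, where $\pi$ has relative dimension $r$, and a section $x$ of $\pi$ with $e\circ x=b$. At a general point of $S=x(B)$ we require $\pi$ to be smooth and $(\pi,e)$ to be an immersion. With $d=(H^r)$, we also require:

{\rm (G1)} $K_{W/B}+R\sim kH+F$, where $R\ge0$ does not contain $S$, $0\le k\le C$, and $F$ is a divisor on $B$ with $\deg F\le C/d$;

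{\rm (G2)} $\la A^2H^{r-1}\ra\le C/\lambda$.
\end{definition}

The generic fiber is geometrically irreducible, since it has a smooth rational point.

Good families are stable under base change $B'\to B$, with $W'$ the normalized main component of $W\times_BB'$. Only (G1) needs checking. Remove from $X$ a subset of codimension two, so that $B$ and $B'$ become finite over $X$ and $\pi$ becomes equidimensional. There the pullback of $K_{W/B}$ exceeds $K_{W'/B'}$ by an effective vertical divisor. Blow up $B'$ so that the preimage of the removed set is a divisor, and add a large multiple of this negligible divisor to $F$.

\begin{lemma}\label{ratio}
There is $\gamma>0$, independent of $\lambda$, such that every good $r$-family with $r\ge2$ satisfies $d\ge\gamma\lambda\,(A^2H^{r-2})\ge\gamma\lambda$.
\end{lemma}

{\bf Proof}: By (P1) there is $\gamma>0$ such that $P-\gamma A$ is big on every smooth $X'\in|A|$. The map $e$ is surjective, so for general $X'$ the divisor $e^{-1}(X')$ is irreducible and dominates $X'$. Hence $e^*P-\gamma A$ is pseudoeffective on it, and
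$$(H^r)\ge\lambda\,(e^*P\cdot AH^{r-2})\ge\gamma\lambda\,(A^2H^{r-2}).$$
The last intersection number is a positive integer. \qed

\begin{prop}\label{cut}
If $r\ge2$ and $\lambda$ is large, a good $r$-family yields a good $(r-1)$-family, with new constants depending only on the old ones.
\end{prop}

{\bf Proof}: By (G1) we have a map $\kappa:\omega_{W/B}\to\OO(kH+F)$ that is an isomorphism at the generic point of $S$. The bundle $\Omega_X^{r-1}(rH)$ is globally generated. Wedging with $r$ general sections of it and applying $\kappa$ gives
$$\iota:\Omega_{W/B}\longrightarrow\OO(N)^{\oplus r},\qquad N=(k+r)H+F .$$
This map is defined on all of $W$ by normality, and is an isomorphism at the generic point of $S$. Locally its components are regular derivations $\partial_1,\dots,\partial_r$ of $\OO_W$ over $B$.

\smallskip
\emph{Step 1: a $\QQ$-divisor of small height.}
The degrees of $b^*H$ and $x^*N$ are less than a constant $C_1$ independent of $\lambda$. By Lemma~\ref{big}, for some $t_0$ the class $C_1A_B+t_0P_B$ remains big after subtracting either of them. Put
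$$m=4r^r(r+1)C_1/d .$$
For $t$ large, choose a $\QQ$-divisor $G_t$ on $B$ lying between $mA_B+tP_B$ and $2mA_B+tP_B$ in the nef order. As all these classes are nef, for divisible $\ell\to\infty$ we have
$$h^0(W,\ell(H+G_t))\ge\frac{\ell^{n+r}\,t^{n-1}\deg b}{r!\,(n-1)!}\,\big(md+o(1)\big).\eqno(1)$$

Suppose a section $\sigma$ vanishes to order $\ge j$ at the generic point of $S$. Then for $|\alpha|=j$ the functions $\partial^\alpha\sigma|_S$ glue to regular sections of $\ell(b^*H+G_t)+jx^*N$ on $B$. They all vanish only if $\sigma$ has order $>j$. For $j<r\ell$, the number of independent sections of that divisor is at most
$$\frac{\ell^n}{n!}\Big(\big(2m+(r+1)C_1\big)A_B+\big(t+(r+1)t_0\big)P_B\Big)^n+o(\ell^n),$$
uniformly in $j$. There are about $(r\ell)^r/r!$ indices with $|\alpha|<r\ell$. So vanishing to order $r\ell$ imposes at most
$$\frac{\ell^{n+r}\,t^{n-1}\deg b}{r!\,(n-1)!}\,\Big(r^r\big(2m+(r+1)C_1\big)+O(1/t)+o(1)\Big)\eqno(2)$$
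conditions. By Lemma~\ref{ratio} we may assume $d\ge4r^r$, and then $r^r(2m+(r+1)C_1)\le\frac34md$. Thus (1) exceeds (2) if first $t$ and then $\ell$ is large.

Rescale the divisor of a section so obtained, and change base to clear denominators. We get an effective $\QQ$-divisor
$$\Theta\sim_\QQ cH+G,\qquad 0<c\le1,\qquad \deg G\le2m,$$
with $G$ an integral divisor on $B$, whose multiplicity at $x$ on the generic fiber is exactly $r$.

\smallskip
\emph{Step 2: an integral divisor of bounded multiplicity.}
On a resolution $\tilde W$ that is an isomorphism over the smooth locus, put
$$V=\pi_*\big(\OO(K_{\tilde W/B}+(r+2)H+G)\otimes\JJ(\Theta)\big).$$
The divisor $H$ is ample and free on the generic fiber of $W$. By Nadel vanishing and Castelnuovo--Mumford regularity there, the sections in $V$ generate $\JJ(\Theta)$ at $x$. The multiplicity being $r$, we have $\JJ(\Theta)\subset\mathfrak m_x$. The restriction theorem, applied to a general smooth curve through $x$, gives $\JJ(\Theta)\not\subset\mathfrak m_x^{r+1}$. See \cite[\S\S9.3--9.5]{La} for these facts.

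By (P3) and Lemma~\ref{lines}(b), after a base change $V$ is generically spanned by invertible subsheaves of degree $>-m$. The sections in one of them vanish at $x$ to an order between $1$ and $r$. Applying $\kappa$, we obtain a section of that order
$$\sigma\in H^0(W,aH+F'),\qquad a\le C,\quad \deg F'\le C/d .\eqno(3)$$

\smallskip
\emph{Step 3: multiplicity one.}
Suppose $\sigma$ has order $\mu\ge2$, and let $0\ne s\in H^0(X,H)$. Some component of $\iota(s\,d\sigma-a\sigma\,ds)$ has order $\mu-1$. It is a section of $(a+1)H+F'+N$. After at most $r-1$ such operations we have (3) with $\sigma$ of order one.

\smallskip
\emph{Step 4: the new family.}
Write ${\rm div}\,\sigma=W_1+Z$, where $W_1$ is the component containing $S$. Let $W'$ be the normalization of $W_1$, to which $x$ lifts. The divisor
$$K_{W/B}+W_1+Z+R\sim(k+a)H+F+F'$$
is Cartier. By adjunction \cite[4.5]{Ko}, its pullback to $W'$ is $K_{W'/B}+R'$ with $R'\ge0$, and $R'$ is zero near a general point of $S$. The fiber degree $d'$ of $W'$ is at most $ad$, so $\deg(F+F')\le C/d'$. This is (G1). Finally, by Lemma~\ref{ratio},
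$$\la A^2H^{r-2}\ra_{W'}\le a\la A^2H^{r-1}\ra_W+\deg F'\cdot(A^2H^{r-2})_W\le C/\lambda,$$
which is (G2). \qed

\medskip
{\bf Proof of Theorem~\ref{curves}}:
The product $X\times X$, with the diagonal as section, is a good $n$-family. Proposition~\ref{cut} gives a good $1$-family, and $\la A^2\ra\le\delta$ for $\lambda$ large.

Over each point of codimension one of $B$, this family is a normal two-dimensional scheme. Let $W$ be a resolution that is the minimal resolution over all these points. By the negativity lemma, (G1) still holds on $W$ with $R\ge0$, outside a subset of codimension two of $B$. The section lifts outside such a subset, and $\pi$ is smooth along it. Therefore
$$-\la S^2\ra=\deg x^*K_{W/B}\le k\,H\cdot P^{n-1}+\deg F\le C_0 .$$
\qed

\section{Bogomolov's lemma along integral curves}

A holomorphic curve $g$ is an \emph{integral curve} of $E\subset\Omega^1_X(\log D)$ if the local sections of $E$ pull back to zero under $g$. Fix a K\"ahler form $\omega$ and a smooth closed $(1,1)$-form $\varpi$ representing $P$. We normalize $dd^c$ so that $-dd^c\log|f|_h^2$ is the Chern form of a metric $h$, where $f$ is a local frame. Now $P$ is an arbitrary nef class.

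\begin{theorem}\label{main}
Let $E\subset\Omega_X^1(\log D)$ be a coherent subsheaf. Assume that
\begin{itemize}
\item[(I)] $c_1(E)\cdot P^{n-1}>0$, or
\item[(II)] $E$ is invertible and $E+P$ is big.
\end{itemize}
Then there are a proper Zariski closed set $Y\supset D$, a number $t>0$ and a continuous function $u:X\setminus Y\to(-\infty,0]$, tending to $-\infty$ along $Y$, such that
$$dd^c(u\circ g)\ge g^*(\omega-t\varpi)\eqno(*)$$
for every integral curve $g$ of $E$ in $X\setminus Y$.
\end{theorem}

{\bf Proof}: We first make some reductions.

A big class contains a K\"ahler current with analytic singularities. This settles the case where $P$ is big, so let $P^n=0$. The behavior along $Y$ can always be arranged at the end: add to $u$ a small multiple of $\log|s|$, with $s$ a section of an ample bundle vanishing on $Y$, then enlarge $Y$ and rescale. It also suffices to construct $u$ on a base, since we can then average it over the fibers of $b$ on the \'etale locus.

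Next, (II) implies (I). Suppose that $P$ has numerical dimension $\nu\le n-2$. Choose $\eta>0$ with $E+P-\eta A$ effective, and take $H$ as in Section~3. Then $A^2H^{n-2}$ grows like $\lambda^\nu$, while $APH^{n-2}=O(\lambda^{\nu-1})$. By (P1), for large $\lambda$ the class $\eta A-P$, and hence $E$, is big on a general surface cut out by members of $|H|$. This contradicts (P2). So $\nu=n-1$, and $E\cdot P^{n-1}=(E+P)P^{n-1}>0$.

Assume (I). By Lemma~\ref{lines}(a), we may replace $X$ by a base on which the preimage of $D$ has simple normal crossings, and $E$ by an invertible sheaf $L$ of positive degree. We choose $A$ and scale $P$ as in Section~2. Let $\theta\in H^0(\Omega^1_X(\log D)\otimes L^{-1})$ be the inclusion.

\smallskip
\emph{Step 1: a pluriform with a pole along the section.}
Fix a rational $\varepsilon\in(0,1)$ so small that $L'=L-\varepsilon(D+A)$ satisfies $2\deg L'>C_0\varepsilon$. Choose $c$ with $cA\pm L'$ nef. On the family of Theorem~\ref{curves} we have $\la L'^2\ra\ge-c^2\delta$ and $\la L'A\ra\ge-c\delta$. So for small $\delta$ the class $M=L'+\varepsilon S$ satisfies
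$$\la M^2\ra\ge2\varepsilon\deg L'-C_0\varepsilon^2-c^2\delta>0,\qquad \la MA\ra\ge\varepsilon-c\delta>0 .$$
By the Hodge index theorem, the form $\la\cdot\,\cdot\ra$ has at most one positive eigenvalue. The classes $A$ and $A_B$ have nonnegative squares and positive product. Hence $\la MA_B\ra>0$, that is, $M$ has positive degree on the general fiber.

In particular $L$ has positive degree on that fiber, and so $\theta$ does not restrict to zero on it. Otherwise $e^*\theta\ne0$ would embed $L$ in the conormal bundle of the fiber, which is trivial.

For large divisible $k$, the sheaf $R^1\pi_*\OO(kM)$ is torsion, and the higher direct images are supported in codimension two. Grothendieck--Riemann--Roch gives
$$\deg\pi_*\OO(kM)\ge\tfrac12k^2\la M^2\ra-O(k)>0 .$$
By Lemma~\ref{lines}(a), after a base change $kM-F$ has a nonzero section for some $F$ with $\deg F>0$. Put $j=k\varepsilon$, an integer with $0<j<k$. Multiplying by a section of $jA$, we obtain a section $\tau\neq0$ of $kL-jD+jS-F$. With $s_D$ and $s_S$ the canonical sections, put
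$$\beta=\tau\,(s_D/s_S)^j\,\theta^k .$$
This is a rational symmetric differential with values in $F^{-1}$. Let $\phi\ne0$ be its restriction to the fibers. On a general fiber, $\phi$ has poles of order at most $\max(j,k-j)<k$. For a local frame $f$ of $F$ and a smooth metric $h$ on $F$, we can therefore define, for general $y\in B$,
$$I(y)=\int_{W_y}|f\phi|^{2/k},\qquad u_0=k\log I-\log|f|_h^2 .$$
The function $u_0$ does not depend on $f$.

\smallskip
\emph{Step 2: an upper bound.}
After a further base change, $W$ is birational to a stable pointed curve $\mathcal C\to B$ whose marked sections $\Sigma$ include the horizontal components of $S+e^*D+{\rm div}\,\tau$ \cite{dJ}.

Let $T$ be a vertical prime divisor of $\mathcal C$ over a divisor of $B$ that is not negligible. At its generic point, $\mathcal C$ is smooth over $B$. So the relative form $dq/q$ is regular there for every rational function $q\neq0$. That point maps to the part of the original family over which $x$ is defined. On this part, $\theta$ is locally a regular combination of forms $dq/q$. The same is true of the relative form $s_D\theta/s_S$, because $s_D\theta$ is regular and $s_S$ is a fiber coordinate along $S$. Hence
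$$\phi=\tau\,\theta^{k-j}(s_D\theta/s_S)^j$$
is regular along $T$.

After subtracting a negligible divisor from $F$, the form $\phi$ is thus a regular section of $\omega^k_{\mathcal C/B}((k-1)\Sigma)\otimes F^{-1}$ on the normal variety $\mathcal C$. Away from the nodes its contribution to $I$ is locally bounded. A node with equation $zw=q(y)$ contributes $O(1+|\log|q(y)||)$. So there is a section $s$ of an ample bundle on $B$ such that $u_0$ is continuous on $\{s\neq0\}$, and $u_0+\eta\log|s|$ is bounded above for every $\eta>0$.

\smallskip
\emph{Step 3: subharmonicity.}
Choose $s$ so that over $\{s\neq0\}$ the family $\mathcal C$ is smooth and equal to $W$, and $S+e^*D+{\rm div}\,\tau$ is supported on $\Sigma$. Let $g$ be a small disc in $\{s\neq0\}$, with coordinate $\zeta$, such that $b\circ g$ is an integral curve of $L$.

On the surface $g^*\mathcal C$, extract a $k$-th root of the section $f\tau(s_D/s_S)^j$ of $kL$ and normalize. We obtain a smooth family $p$ of compact curves over the disc, carrying a one-form $\gamma$ with $\gamma^k=f\beta$.

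We claim that $\gamma$ is holomorphic on the total space. Along $e^{-1}(D)$ it is a logarithmic form times a positive power of a local equation, hence holomorphic. Along $S=\{z=0\}$ we use that $b\circ g$ is an integral curve. This says that $\theta=a_1\,dz+za_2\,d\zeta$ with $a_1,a_2$ holomorphic. So $z^{-\varepsilon}\theta$ is $z^{1-\varepsilon}$ times a logarithmic form, and the claim follows.

Up to a positive constant, $I\circ g=p_*(i\gamma\wedge\bar\gamma)$, and
$$i\partial\bar\partial\,p_*(i\gamma\wedge\bar\gamma)=p_*(d\gamma\wedge\overline{d\gamma})\ge0 .$$
This holds for every holomorphic frame of $g^*F$. Hence $\log I\circ g$ is subharmonic, that is,
$$dd^c(u_0\circ g)\ge g^*c_1(F,h).$$

By Lemma~\ref{big}, $F+tP_B$ is big for some $t$. Add to $u_0+\eta\log|s|$ the potential of a K\"ahler current with analytic singularities in this class. For $\eta$ small, a multiple of the sum, minus a constant, is the required function. \qed

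\medskip
Since $u\le0$, the inequality $(*)$ extends across the isolated points at which an integral curve meets $Y$. Integrating it gives the following corollary, in which $T$ denotes the Nevanlinna characteristic. The genus plays no role.

\begin{cor}\label{deg}
Under {\rm (I)} or {\rm (II)} there is $t$ such that $A\cdot\Gamma\le t\,P\cdot\Gamma$ for every compact integral curve $\Gamma\not\subset Y$, and $T_A(r)\le t\,T_P(r)+O(1)$ for every entire integral curve not contained in $Y$.
\end{cor}

\section{Hyperbolicity relative to a nef class}

Write $N^{(1)}_D$ for the counting function of $D$ without multiplicities. Write $\mathcal S(r)$ for a term that is $O(\log^+T_A(r)+\log r)$ outside a set of radii of finite measure. The next theorem concerns arbitrary entire curves.

\begin{theorem}\label{smt}
Let $P$ be nef with $A\cdot P^{n-1}>0$, and let $\varepsilon>0$. There are $t>0$ and a proper Zariski closed set $Y$ such that every entire curve $f:\CC\to X$ not contained in $Y$ satisfies
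$$T_{K_X+D}(r)\le n\,N^{(1)}_D(r)+\varepsilon\,T_A(r)+t\,T_P(r)+\mathcal S(r).$$
In particular, if $X$ is of general type, then $T_A\le t\,T_P+\mathcal S$ for suitable $t$ and $Y$.
\end{theorem}

{\bf Proof}: As $P$ is nef, $t$ can be increased at the cost of an arbitrarily small multiple of $T_A$. Scale $P$ so that $A\cdot P^{n-1}=1$. If $P$ is big or $(K_X+D)P^{n-1}\le0$, then $\varepsilon A+tP-K_X-D$ is big for large $t$, and we are done.

Otherwise Lemma~\ref{lines}(a) gives a base $b:B\to X$, say of degree $q$, and an invertible sheaf $L\subset b^*\Omega_X^1(\log D)$ with
$$n\deg L>\max\big(0,\ \deg(K_X+D)-\varepsilon\big).$$
We may assume that $b^{-1}(D)$ has simple normal crossings. The product of the conjugates of the inclusion is a nonzero section $\Psi$ of $S^q\Omega^1_X(\log D)\otimes\OO(-b_*L)$.

If $f^*\Psi\not\equiv0$, the lemma on the logarithmic derivative \cite{NW} gives $T_{b_*L}\le qN_D^{(1)}+\mathcal S$. We conclude because $\frac nq\,b_*L+\varepsilon A+tP-K_X-D$ is big for large $t$, by Lemma~\ref{big}.

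If $f^*\Psi\equiv0$, then some component of the branched covering of $\CC$ induced by $b$ is an integral curve of $L$. Apply Theorem~\ref{main} on $B$ and average $u$ over the sheets of this component. Jensen's formula gives $T_A\le t\,T_P+O(1)$, which is stronger than required. \qed

\begin{cor}\label{fol}
Let $\mathcal F$ be a foliation by curves on a manifold $X$ of general type. Assume that each singular point has invertible linear part and finitely many separatrices, and that $K_{\mathcal F}$ is nef of numerical dimension at least $n-1$. Then no entire curve tangent to $\mathcal F$ is Zariski dense.
\end{cor}

{\bf Proof}: Suppose $f$ is such a curve. We use McQuillan's refined tautological inequality \cite{Mc}, which is short in this case. Blow up the singular points, with exceptional divisor $G$. Then $T_{\mathcal F}$ pulls back to a subbundle of $T(-\log G)$, so $T_{K_{\mathcal F}}\le N_G^{(1)}+\mathcal S$.

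Given $\eta>0$, for large $k$ some nonzero section of $kA$ vanishes to order at least $k/\eta$ along each separatrix, since $n\ge2$. Hence $N_G^{(1)}\le\eta T_A+O(1)$. Theorem~\ref{smt} with $P=K_{\mathcal F}$ now gives $T_A=\mathcal S$. So $f$ is rational, a contradiction. \qed

\medskip
For maps whose image has codimension one, case (II) of Theorem~\ref{main} removes all conditions on the numerical dimension. Let $\PP$ be the bundle of hyperplanes in $T_X$, let $L\subset\Omega_X^1$ be the tautological conormal line on $\PP$, and put
$$Q=K_X-L=\det(\Omega^1_X/L).$$
Let $\Delta$ be the unit disc. A map $\Phi$ of generic rank $n-1$ from an $(n-1)$-fold to $X$ has a meromorphic Gauss lift $\tilde\Phi$ to $\PP$.

\begin{theorem}\label{codim}
Let $X$ be of general type with $\Omega^1_X$ nef.

{\rm (1)} There is a proper Zariski closed subset of $X$ containing the image of every holomorphic map $\Phi:\CC\times\Delta^{n-2}\to X$ of generic rank $n-1$.

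{\rm (2)} The Kobayashi--Eisenman $(n-1)$-pseudometric of $X$ is locally bounded below by a Hermitian metric outside a proper Zariski closed subset of $\PP$.

Without the hypothesis on $\Omega^1_X$, {\rm (1)} holds for the maps whose Gauss lift lies in a given closed subvariety of $\PP$ on which $Q$ is nef.
\end{theorem}

{\bf Proof}: If $\Omega^1_X$ is nef, so is $Q$. Let $Z\subset\PP$ be an irreducible subvariety that dominates $X$ and on which $Q$ is nef. On a resolution of $Z$, the line $L$ is a subsheaf of the cotangent bundle. Moreover $L+2Q=K_X+Q$ is big there, because $Q$ is relatively ample over $X$.

Give $Q$ the metric induced by $\omega$. Apply Theorem~\ref{main}(II) with $P=2Q$, with $\varpi$ twice the Chern form of $Q$, and with a K\"ahler form dominating the pullback of $\omega$. Enlarging $Y$, we may regard $u$ as a function on the complement of a proper closed subset $Y_Z$ of $Z$.

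If $\tilde\Phi$ lies in $Z$, all curves in its image are integral curves of $L$. Put
$$v=e^{(u\circ\tilde\Phi)/2t}\,|\Lambda^{n-1}d\Phi|^2 .$$
This function extends continuously by zero to the points where $\Phi$ drops rank or $\tilde\Phi$ meets $Y_Z$. Where $v>0$, the Jacobian is a frame of $\tilde\Phi^*Q^{-1}$, so $(*)$ gives
$$dd^c\log v\ge\Phi^*\omega/2t .$$

Let $v_0$ be the Poincar\'e volume density of a relatively compact polydisc in the source. If $v\not\equiv0$, then $v/v_0$ has a positive interior maximum. There $dd^c\log v_0\ge\Phi^*\omega/2t$. Taking determinants and using $u\le0$, we find $v\le Cv_0$ at that point, and hence on the whole polydisc. The constant $C$ depends only on $n$ and $t$.

For $Z=\PP$ this proves (2). For $\Phi$ as in (1), let the radius of the first factor tend to infinity. We get $v\equiv0$, so $\tilde\Phi$ lies in $Y_Z$. We repeat the argument on each component of $Y_Z$ that dominates $X$. After finitely many steps only subvarieties not dominating $X$ remain, and their images form the required closed set. \qed

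\medskip
{\bf REMARK:} The hypothesis on $P$ in Theorem~\ref{smt} cannot be dropped without solving the conjecture, since the case $P=0$ would exclude Zariski dense entire curves on all manifolds of general type. The natural next step is the following.

\begin{question}
Does Theorem~\ref{main} hold for $E$ of any rank, provided that $P$ is nef and $\det E+P$ is big?
\end{question}

\end{document}
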